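\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,url}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{obs}[thm]{Observation}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\aw}{\operatorname{aw}}
\newcommand{\ar}{\operatorname{ar}}
\newcommand{\rank}{\operatorname{rank}}

\title{Almost rainbow arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-term arithmetic progression is almost rainbow if it receives at least $k-1$ colors. Let $\ar([n],k)$ be the least number of colors in a coloring of $\{1,\dots,n\}$ under which every $k$-term progression is almost rainbow. Estimating $\ar([n],4)$ is a problem of Erd\H{o}s, for which the best upper bound in the literature is $n^{1/4+o(1)}$. We prove that $\ar([n],k)\le\exp((\log n)^{1-c})$ for every fixed $k$ and all large $n$, where $c>0$ is an absolute constant. This is best possible apart from the value of $c$. The number of colors remains $n^{o(1)}$ for $k$ as large as $(\log n)^{1-\varepsilon}$.

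The same bounds hold in the cyclic group $\Z_n$, whatever the factorization of $n$. Both results come from a coloring of a high-dimensional grid in which no line contains two monochromatic pairs.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

Let $S$ be a finite subset of an abelian group; our examples are $[n]:=\{1,\dots,n\}$ and $\Z_n$. A \emph{$k$-AP} in $S$ consists of $k$ distinct elements $a,a+d,\dots,a+(k-1)d$ of $S$. Given a coloring of $S$, a \emph{monochromatic pair} is a set of two distinct elements with the same color. A $k$-AP is \emph{rainbow} if it contains no monochromatic pair. It is \emph{almost rainbow} if it contains at most one, or equivalently, if it receives at least $k-1$ colors. The \emph{almost rainbow number} $\ar(S,k)$ is the least number of colors in a coloring of $S$ under which every $k$-AP is almost rainbow. We always take $k\ge3$, and $\log$ is the natural logarithm.

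Butler et al.~\cite{Butler} asked how many colors can be used while no $k$-AP in $[n]$ is rainbow. Using Behrend's construction~\cite{Behrend}, they showed that the answer is $n^{1-o(1)}$ for $k\ge4$. We study the opposite extreme: how few colors can be used while every $k$-AP is rainbow, or nearly so? Making every $k$-AP rainbow takes at least $\lfloor n/k\rfloor$ colors (Observation~\ref{obs:basic}), although Pach and Tomon~\cite{PT} showed that far fewer suffice if $o(n)$ integers may be left uncolored. The almost rainbow number measures what is saved by allowing a single repetition instead.

For $k=3$ we are only forbidding monochromatic $3$-APs, and Behrend's construction gives $\ar([n],3)\le\exp(O(\sqrt{\log n}))$. The problem of estimating $\ar([n],4)$ was posed by Erd\H{o}s~\cite{Erdos} and is Problem~160 in~\cite{Bloom}. For every fixed $k$ the local lemma gives $\ar([n],k)=O(n^{1/2})$. Hunter observed (see~\cite{SD}) that colorings of Behrend's type remove every forbidden pattern on a $4$-AP except the symmetric pattern $ABBA$. Deng, Tidor and Zhao~\cite{DTZ} avoided that pattern with $O(n^{0.356})$ colors, and they conjectured that it and its analogues on all symmetric configurations can be avoided with $n^{o(1)}$ colors. Shi and Dong~\cite{SD} recently used norm forms to prove $\ar([n],4)\le n^{1/4+o(1)}$. They also noted that the Chevalley--Warning theorem limits what polynomials of bounded degree can achieve in their framework.

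We begin with $S=[n]$, where we show that $\ar([n],k)=\exp\bigl((\log n)^{\Theta(1)}\bigr)$, even when $k$ grows with $n$.

\begin{thm}\label{thm:n}
There is an absolute constant $c>0$ such that for each fixed $0<\varepsilon<1$, all sufficiently large $n$, and all $3\le k\le(\log n)^{1-\varepsilon}$,
\[
\exp\bigl(c(\log n)^{1/9}\bigr)\le\ar([n],k)\le\exp\bigl((\log n)^{1-c\varepsilon}\bigr).
\]
\end{thm}

The lower bound (Lemma~\ref{lem:lower}) is an immediate consequence of known bounds in Roth's theorem. The new part is the upper bound (Lemma~\ref{lem:upper}). The constant $c$ that we obtain is extremely small, and the correct power of $\log n$ remains open. The upper bound implies the most general coloring conjecture of Deng, Tidor and Zhao, in a quantitative form and in every dimension (Corollary~\ref{cor:patterns}).

Next we take $S=\Z_n$. Progressions that wrap around do not change the answer.

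\begin{thm}\label{thm:Zn}
The bounds of Theorem~\ref{thm:n} also hold for $\ar(\Z_n,k)$.
\end{thm}

This is deduced from the integer case in Lemma~\ref{lem:Zn}. Both theorems rest on a geometric statement, in which the length of the progression plays no role.

\begin{thm}\label{thm:grid}
There are absolute constants $C>0$ and $0<\gamma<1$ such that for all integers $M\ge2$ and $D\ge1$, the grid $\{0,1,\dots,M-1\}^D$ has a coloring with at most
\[
M^{\,CD^{1-\gamma}\log\log(3M)}
\]
colors in which every line of $\R^D$ contains at most one monochromatic pair.
\end{thm}

The paper is organized as follows. Theorem~\ref{thm:grid} is proved in Section~\ref{sec:grid}. Section~\ref{sec:n} treats $\ar([n],k)$, with Theorem~\ref{thm:n} proved in Section~\ref{ssec:main} and two consequences given in Section~\ref{ssec:more}. Theorem~\ref{thm:Zn} is proved in Section~\ref{sec:Zn}, and Section~\ref{sec:open} lists open problems. We close the introduction with two elementary facts.

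\begin{obs}\label{obs:basic}
We have $\ar([n],k)\le\ar(\Z_n,k)$. A coloring of $[n]$ under which every $k$-AP is rainbow uses at least $\lfloor n/k\rfloor$ colors.
\end{obs}

\begin{proof}
Reduction modulo $n$ takes each $k$-AP in $[n]$ to a $k$-AP in $\Z_n$. Any two elements of $[\lfloor n/k\rfloor]$ are the first two terms of a $k$-AP in $[n]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Colorings of the grid}\label{sec:grid}

We first describe the plan. Split the coordinates into blocks, and let the color of a point $x$ record the Euclidean norm of each block $x_b$. As in Behrend's argument, two monochromatic pairs on a line with direction $e$ must then have the same midpoint. The lists of norms belonging to the two pairs differ at precisely those blocks $b$ for which $e_b\ne0$.

Now let the color of $x$ also record $U(x)$, where $U$ is a linear map of small rank that depends on the list of norms of $x$. Each of the two pairs then places $e$ in the kernel of its own map. The two lists together determine the first block on which $e$ is nonzero, and we choose the maps so that the two kernel conditions together force that block to vanish. The difficulty is that each map must be chosen from one list alone.

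Sections~\ref{ssec:comb} and~\ref{ssec:first} construct these maps, using two ideas from other subjects. Our use of the identity~\eqref{eq:comm} below is a polynomial version of the coded caching scheme of Maddah-Ali and Niesen~\cite{MN}, which was extended to linear combinations by Wan et al.~\cite{Wan}. (Caching with polynomially many packets was first achieved, by a different method, in~\cite{STD}.) The device of expanding a product, and assigning each term to one of two parties according to the types of its factors, is modeled on a protocol of Babai, G\'al, Kimmel and Lokam~\cite{BGKL}. No results from these papers are needed.

%------------------------------------------------------------------
\subsection{Linear combinations}\label{ssec:comb}

In Sections~\ref{ssec:comb} and~\ref{ssec:first}, $\F$ is any field and $\ell$ is a positive integer. The letter $S$ now denotes a subset of $[\ell]$, and $\bar S:=[\ell]\setminus S$.

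Consider polynomials over $\F$ in variables $y_1,\dots,y_v$. Write $y_j$ also for the operator of multiplication by $y_j$, and $\partial_i$ for the formal derivative with respect to $y_i$. The product rule says that
\begin{equation}\label{eq:comm}
\partial_iy_j-y_j\partial_i=\delta_{ij}\,\mathrm{Id}.
\end{equation}
The homogeneous polynomials of degree $t$ form a space of dimension $d_t=\binom{v+t-1}{t}$, and
\begin{equation}\label{eq:dims}
\frac{d_{t-1}}{d_t}=\frac{t}{v+t-1},\qquad\frac{d_{t+1}}{d_t}=\frac{v+t}{t+1}.
\end{equation}
We will use several disjoint groups of variables. Operators belonging to different groups commute.

The first lemma forces a linear combination $\sum_J\alpha_JE_J$ to vanish by means of two small systems of equations. One of them treats each $E_J$ separately, and the other does not depend on $\alpha$.

\begin{lem}\label{lem:comb}
Let $t$ be a positive integer and $V:=t^{2\ell}$. Let $Y$ be the space of polynomials in $\ell$ groups of $t^2$ variables that are homogeneous of degree $t$ in each group. There are a linear map $\Psi$ defined on $Y^V$, and for each $\alpha\in\F^V$ a linear map $\Phi_\alpha$ defined on $Y$, with the following properties.
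\begin{enumerate}
\item[(a)] $\rank\Phi_\alpha\le2^\ell V^{-1/8}\dim Y$ and $\rank\Psi\le2^\ell V^{7/8}\dim Y$.
\item[(b)] If $E=(E_J)\in Y^V$ satisfies $\Psi(E)=0$, and $\Phi_\alpha(E_J)=0$ for every $J$, then $\sum_J\alpha_JE_J=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v:=t^2$, index the $V$ coordinates by $[v]^\ell$, and denote the variables of the $r$th group by $y^{(r)}_1,\dots,y^{(r)}_v$. For $K\in[v]^S$, let $y_K:=\prod_{r\in S}y^{(r)}_{K_r}$, and let $\partial_K$ be the corresponding product of derivatives. Write $I_S$ for the restriction of $I\in[v]^\ell$ to $S$. Multiplying together $\ell$ copies of~\eqref{eq:comm}, one for each group, we get
\[
\delta_{IJ}\,\mathrm{Id}=\sum_{S\subseteq[\ell]}(-1)^{|S|}\,\partial_{I_{\bar S}}\,y_J\,\partial_{I_S}\qquad(I,J\in[v]^\ell).
\]
Hence
\[
\sum_J\alpha_JE_J=\sum_{S\subseteq[\ell]}(-1)^{|S|}X_S,\qquad\text{where}\quad X_S:=\sum_{I,J}\alpha_I\,\partial_{I_{\bar S}}\,y_J\,\partial_{I_S}E_J.
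\]
For each $S$ we give $\Phi_\alpha$ or $\Psi$ some components whose vanishing implies $X_S=0$.

\medskip\noindent\emph{Case 1: $|S|\ge3\ell/4$.}
For each $K\in[v]^{\bar S}$, give $\Phi_\alpha$ the component
\[
\phi_{S,K}:=\sum_{I:\,I_{\bar S}=K}\alpha_I\,\partial_{I_S}.
\]
Then $X_S=\sum_{K,J}\partial_K\,y_J\,\phi_{S,K}(E_J)$, which vanishes under the hypotheses of (b). Each $\phi_{S,K}$ lowers the degree by one in $|S|$ groups, and $d_{t-1}/d_t\le1/t$ by~\eqref{eq:dims}. So these components have total rank at most
\[
v^{\ell-|S|}\,t^{-|S|}\dim Y=t^{2\ell-3|S|}\dim Y\le V^{-1/8}\dim Y.
\]

\noindent\emph{Case 2: $|S|<3\ell/4$.}
For each $K\in[v]^S$, give $\Psi$ the component
\[
\psi_{S,K}(E):=\sum_{J:\,J_S=K}y_{J_{\bar S}}E_J.
\]
Since $y_{J_{\bar S}}$ commutes with $\partial_{I_S}$, we have $X_S=\sum_{I,K}\alpha_I\,\partial_{I_{\bar S}}\,y_K\,\partial_{I_S}\psi_{S,K}(E)$, which again vanishes. Each $\psi_{S,K}$ raises the degree by one in $\ell-|S|$ groups, and $d_{t+1}/d_t=t$. So these components have total rank at most
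\[
v^{|S|}\,t^{\ell-|S|}\dim Y=t^{\ell+|S|}\dim Y\le V^{7/8}\dim Y.
\]

This proves (b), and summing over the $2^\ell$ sets $S$ gives (a).
\end{proof}

\begin{rem}\label{rem:tensor}
Let $W$ be a finite-dimensional vector space. Applying Lemma~\ref{lem:comb} to each coordinate with respect to a basis of $W$, we see that it remains true with $W\otimes Y$ in place of $Y$. The map $\Phi_\alpha$ then acts only on the factor $Y$, so it commutes with linear maps that act only on the other factor.
\end{rem}

%------------------------------------------------------------------
\subsection{The first nonzero block}\label{ssec:first}

We fix the following constants, which have not been optimized:
\[
s:=2^{1600},\qquad t:=2^{841},\qquad\rho:=2^{120},\qquad\nu:=2s^2=2^{3201},\qquad\tau:=\nu/\rho.
\]
Let $Y$ and $V=2^{1682\ell}$ be as in Lemma~\ref{lem:comb}. Take $\ell$ further groups of $\nu$ variables $z^{(r)}_{g,j}$, where $r\in[\ell]$ and $(g,j)\in[s]\times[2s]$. Let $Z$ be the space of polynomials in these variables that are homogeneous of degree $\tau$ in each group, and put $H:=Z\otimes Y$.

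A \emph{leaf} is a word $b=b_1\cdots b_\ell\in[s]^\ell$. We order the leaves lexicographically. Our vectors $x=(x_b)$ have one block $x_b\in H$ for each leaf $b$. They form a space $X$ of dimension
\begin{equation}\label{eq:Gamma}
D=s^\ell\dim H=\Gamma^\ell,\qquad\text{where}\quad\Gamma:=s\binom{\nu+\tau-1}{\tau}\binom{t^2+t-1}{t}.
\end{equation}
Note that $\Gamma\ge2s$ is an absolute constant.

\begin{defn}
A \emph{labeling} is a function $a$ that assigns an element of $[2s]$ to each nonempty word over $[s]$ of length at most $\ell$. Two labelings $a,a'$ \emph{point to} the leaf $b^*$ if, for each $r\in[\ell]$, writing $\sigma=b^*_1\cdots b^*_{r-1}$, we have
\[
a(\sigma b^*_r)=a'(\sigma b^*_r)\qquad\text{and}\qquad a(\sigma g)\ne a'(\sigma g)\quad\text{for all }b^*_r<g\le s.
\]
\end{defn}

The next result is the main step of the proof.

\begin{prop}\label{prop:first}
For each labeling $a$ there is a linear map $U_a$ defined on $X$, of rank at most $4^{-\ell}D$, such that the following holds. Suppose that $a,a'$ point to $b^*$, and that $e\in X$ satisfies $e_b=0$ for all $b<b^*$. If $U_a(e)=0$ and $U_{a'}(e)=0$, then $e_{b^*}=0$.
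\end{prop}

\begin{proof}
For a labeling $a$, a leaf $b$ and $r\in[\ell]$, define two operators in the $r$th group of $z$-variables:
\[
\zeta^a_{b,r}:=z^{(r)}_{b_r,\,a(b_1\cdots b_r)},\qquad\qquad
\Delta^a_{b,r}:=\sum_{g\in[s]}\frac{\partial}{\partial z^{(r)}_{g,\,a(b_1\cdots b_{r-1}g)}}.
\]
The operator $\Delta^a_{b,r}$ depends on $b$ only through $b_1\cdots b_{r-1}$. By~\eqref{eq:comm},
\begin{equation}\label{eq:test}
\Delta^a_{b,r}\zeta^{a'}_{b,r}-\zeta^{a'}_{b,r}\Delta^a_{b,r}=
\begin{cases}
\mathrm{Id}&\text{if }a(b_1\cdots b_r)=a'(b_1\cdots b_r),\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Put $\zeta^a_b:=\prod_{r\in[\ell]}\zeta^a_{b,r}$ and $\Delta^a_{b,S}:=\prod_{r\in S}\Delta^a_{b,r}$.

\medskip\noindent\emph{Definition of the maps.}
Call $S\subseteq[\ell]$ \emph{large} if $|S|\ge\ell/40$, and \emph{small} otherwise. Suppose $S$ is small. For $K\in([s]\times[2s])^S$, let $\partial_K:=\prod_{r\in S}\partial/\partial z^{(r)}_{K_r}$. Define scalars $\alpha^{a,S}_{b,K}$ and linear functions $E^{a,S}_{b,K}$ of $x\in X$ by
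\begin{equation}\label{eq:alphaE}
\Delta^a_{b,S}=\sum_K\alpha^{a,S}_{b,K}\,\partial_K,\qquad\qquad E^{a,S}_{b,K}(x):=\zeta^a_b\,\partial_Kx_b,
\end{equation}
where the first formula comes from expanding the product. Then $E^{a,S}_{b,K}(x)\in Z_S\otimes Y$, where $Z_S$ consists of the polynomials in the $z$-variables that are homogeneous of degree $\tau$ in each group in $S$, and of degree $\tau+1$ in each other group. By~\eqref{eq:dims}, $\dim Z_S\le(2\rho)^\ell\dim Z$.

The number of pairs $(b,K)$ is at most $s^\ell\nu^{\ell/40}\le2^{1681\ell}\le V$. Fix an injection of these pairs into the $V$ coordinates of Lemma~\ref{lem:comb}, the same for all labelings, and fill the unused coordinates with zeros. We obtain $\alpha^{a,S}\in\F^V$ and $E^{a,S}(x)\in(Z_S\otimes Y)^V$. Using Remark~\ref{rem:tensor}, we let $U_a(x)$ have the following components:
\begin{enumerate}
\item[(i)] $\Delta^a_{b,S}\,x_b$, for every large $S$ and every leaf $b$;
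\item[(ii)] $\Phi_{\alpha^{a,S}}(x_b)$, for every small $S$ and every leaf $b$;
\item[(iii)] $\Psi(E^{a,S}(x))$, for every small $S$.
\end{enumerate}

\noindent\emph{The rank.}
By~\eqref{eq:dims}, lowering the degree in one group of $z$-variables from $\tau$ to $\tau-1$ multiplies the dimension by at most $1/\rho$. So for a fixed large $S$, the components (i) have total rank at most $\rho^{-|S|}D\le8^{-\ell}D$. For a fixed small $S$, the components (ii) have total rank at most $2^\ell V^{-1/8}D\le2^{-209\ell}D$, and the component (iii) has rank at most
\[
2^\ell V^{7/8}(2\rho)^\ell\dim H=2^{(1+1471.75+121-1600)\ell}D\le2^{-6\ell}D.
\]
Thus each of the $2^\ell$ sets $S$ contributes at most $8^{-\ell}D$, and $\rank U_a\le4^{-\ell}D$.

\medskip\noindent\emph{The block $e_{b^*}$ vanishes.}
Let $a,a',b^*,e$ be as in the statement. For each leaf $b$, consider the following operator on $H$, whose factors commute:
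\[
\Pi_b:=\prod_{r=1}^\ell\Bigl(\Delta^a_{b^*,r}\,\zeta^{a'}_{b,r}-\zeta^{a'}_{b,r}\,\Delta^a_{b,r}\Bigr).
\]
Note that the first derivative in each factor belongs to $b^*$ and the second to $b$. By~\eqref{eq:test}, $\Pi_{b^*}=\mathrm{Id}$. Suppose $b>b^*$, and let $r$ be the first position at which they differ. Then $\Delta^a_{b^*,r}=\Delta^a_{b,r}$ and $b_r>b^*_r$, so the $r$th factor is zero by~\eqref{eq:test}. Hence $\Pi_b=0$. Since $e_b=0$ for $b<b^*$, we conclude that
\[
e_{b^*}=\sum_b\Pi_be_b=\sum_{S\subseteq[\ell]}(-1)^{|S|}\Delta^a_{b^*,\bar S}\,T_S,\qquad\text{where}\quad T_S:=\sum_b\zeta^{a'}_b\,\Delta^a_{b,S}\,e_b.
\]
It remains to show that every $T_S$ is zero. If $S$ is large, this follows from the components (i) of $U_a(e)$. If $S$ is small, then~\eqref{eq:alphaE} gives
\[
T_S=\sum_{b,K}\alpha^{a,S}_{b,K}\,E^{a',S}_{b,K}(e).
\]
The components (ii) of $U_a(e)$ vanish, so for all $b$ and $K$,
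\[
\Phi_{\alpha^{a,S}}\bigl(E^{a',S}_{b,K}(e)\bigr)=\zeta^{a'}_b\,\partial_K\,\Phi_{\alpha^{a,S}}(e_b)=0.
\]
The component (iii) of $U_{a'}(e)$ vanishes, so $\Psi(E^{a',S}(e))=0$. By Lemma~\ref{lem:comb}(b) and Remark~\ref{rem:tensor}, $T_S=0$.
\end{proof}

%------------------------------------------------------------------
\subsection{Proof of Theorem~\ref{thm:grid}}

To turn lists of norms into labelings, we use a standard family of hash functions.

\begin{lem}\label{lem:hash}
For each prime $p$ there is a family $\mathcal H_p$ of at most $\lceil2^{\ell+1}s\ell\log p\rceil$ tuples $h=(h_1,\dots,h_\ell)$ of functions $h_r:\F_p\to[2s]$ with the following property. Suppose that for each $r\in[\ell]$ we are given a list of at most $s$ pairs of distinct elements of $\F_p$. Then some $h\in\mathcal H_p$ satisfies $h_r(u)\ne h_r(u')$ for every $r$ and every pair $u,u'$ in the $r$th list.
\end{lem}

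\begin{proof}
A uniformly random $h_r$ fails on the $r$th list with probability at most $s/(2s)=1/2$. So a random tuple succeeds with probability at least $2^{-\ell}$. The probability that $\lceil2^{\ell+1}s\ell\log p\rceil$ independent tuples all fail is therefore less than $p^{-2s\ell}$. There are at most $p^{2s\ell}$ systems of lists, so the lemma follows from the union bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
By appending zero coordinates we may assume that $D=\Gamma^\ell$ for some $\ell\ge1$; this increases $D$ by a factor of at most $\Gamma$. Following~\eqref{eq:Gamma}, split each $x\in\R^D$ into $s^\ell$ blocks $x_b$ of equal length, indexed by the leaves. For a prime $p$, use a basis of $H$ to identify $\F_p^D$ with the space $X$ over $\F_p$, and let $U^{(p)}_a$ be the maps of Proposition~\ref{prop:first} over $\F_p$.

Put $B:=DM^2$. By Chebyshev's estimate $\sum_{p\le P}\log p=\Theta(P)$, there is a number
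\[
P=O(\ell\log B)=O(\ell^2\log M)
\]
such that the product of the primes up to $P$ exceeds $B^{s\ell}$.

\medskip\noindent\emph{The coloring.}
For $r\in[\ell]$, a word $\sigma$ of length $r-1$ and $g\in[s]$, put
\[
Q_{\sigma g}(x):=\sum_{b:\ b_1\cdots b_{r-1}=\sigma,\ b_r<g}\|x_b\|^2.
\]
If $x$ is a grid point, this is an integer in $[0,B)$. For a prime $p\le P$ and $h\in\mathcal H_p$, define a labeling by
\[
a_{p,h,x}(\sigma g):=h_r\bigl(Q_{\sigma g}(x)\bmod p\bigr).
\]
The color of $x$ consists of the numbers $\|x_b\|^2$ for all leaves $b$, together with the vectors
\[
U^{(p)}_{a_{p,h,x}}(x\bmod p)\qquad(p\le P\text{ prime},\ h\in\mathcal H_p).
\]
The numbers $\|x_b\|^2$ determine all the labelings $a_{p,h,x}$. Since $s^\ell\le2^{-\ell}D$, the logarithm of the number of colors is at most
\begin{align*}
s^\ell\log B+\sum_{p\le P}|\mathcal H_p|\,4^{-\ell}D\log p
&=O\bigl(\ell\,2^{-\ell}D\,P\log P\bigr)\\
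&=O\bigl(\ell^4\,2^{-\ell}D\log M\log\log(3M)\bigr).
\end{align*}
Define $\gamma$ by $\Gamma^\gamma=3/2$. Then $\ell^42^{-\ell}=O(D^{-\gamma})$, so the number of colors is as claimed.

\medskip\noindent\emph{No line contains two monochromatic pairs.}
Suppose that $\{x,y\}$ and $\{x',y'\}$ are different monochromatic pairs on one line. Let $e\in\Z^D$ be a direction vector of the line whose entries have greatest common divisor $1$, and let $o$ be the point of the line nearest the origin. We have $\|o+\xi e\|^2=\|o\|^2+\xi^2\|e\|^2$ for real $\xi$, and points of the same color have the same norm. So we may write
\[
x=o+\tfrac q2e,\quad y=o-\tfrac q2e,\qquad x'=o+\tfrac{q'}2e,\quad y'=o-\tfrac{q'}2e,
\]
where $q$ and $q'$ are positive and distinct. Since $qe=x-y$ and $q'e=x'-y'$, both $q$ and $q'$ are integers less than $M$, and every entry of $qq'e$ has absolute value less than $M^2$.

For each leaf $b$, the equality $\|x_b\|=\|y_b\|$ gives $\langle o_b,e_b\rangle=0$. Therefore
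\begin{equation}\label{eq:gap}
\|x_b\|^2-\|x'_b\|^2=\tfrac14\bigl(q^2-q'^2\bigr)\|e_b\|^2.
\end{equation}
Let $b^*$ be the first leaf with $e_{b^*}\ne0$. Fix $r\in[\ell]$ and put $\sigma=b^*_1\cdots b^*_{r-1}$. Every leaf in the sum defining $Q_{\sigma b^*_r}$ precedes $b^*$, whereas for $g>b^*_r$ the sum defining $Q_{\sigma g}$ includes $b^*$. The nonzero differences in~\eqref{eq:gap} all have the same sign, so
\begin{equation}\label{eq:Q}
Q_{\sigma b^*_r}(x)=Q_{\sigma b^*_r}(x')\qquad\text{and}\qquad Q_{\sigma g}(x)-Q_{\sigma g}(x')\ne0\quad\text{for }b^*_r<g\le s.
\end{equation}

Take the nonzero differences in~\eqref{eq:Q} for all $r$, together with one nonzero entry of $qq'e_{b^*}$. These are at most $s\ell$ nonzero integers, each of absolute value less than $B$. By the choice of $P$, some prime $p\le P$ divides none of them. By Lemma~\ref{lem:hash} and~\eqref{eq:Q}, there is $h\in\mathcal H_p$ such that the labelings
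\[
a:=a_{p,h,x}=a_{p,h,y}\qquad\text{and}\qquad a':=a_{p,h,x'}=a_{p,h,y'}
\]
point to $b^*$. Let $\bar e$ be the reduction of $e$ modulo $p$. Both pairs are monochromatic, so $U^{(p)}_a(q\bar e)=0$ and $U^{(p)}_{a'}(q'\bar e)=0$. As $p$ does not divide $qq'$, both maps vanish on $\bar e$. Proposition~\ref{prop:first} now gives $\bar e_{b^*}=0$, contrary to the choice of $p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$\ar([n],k)$}\label{sec:n}

\subsection{Main results for $\ar([n],k)$}\label{ssec:main}

\subsubsection{Theorem~\ref{thm:n}: Proof of lower bound}

We use the theorem of Kelley and Meka, with the exponent obtained by Bloom and Sisask. Any improvement of that exponent carries over to Theorem~\ref{thm:n}.

\begin{thm}[\cite{KM,BS}]\label{thm:KM}
There is an absolute constant $\kappa>0$ such that for all sufficiently large $m$, every subset of $[m]$ without a $3$-AP has at most $m\exp(-\kappa(\log m)^{1/9})$ elements.
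\end{thm}

\begin{lem}\label{lem:lower}
If $n$ is sufficiently large and $3\le k\le\log n$, then $\ar([n],k)\ge\exp\bigl(\frac\kappa2(\log n)^{1/9}\bigr)$.
\end{lem}

\begin{proof}
Put $m:=\lfloor n/k\rfloor\ge\sqrt n$. Every $3$-AP in $[m]$ is the beginning of a $k$-AP in $[n]$. So if every $k$-AP is almost rainbow, no color class contains a $3$-AP inside $[m]$. Now apply Theorem~\ref{thm:KM} to each color class.
\end{proof}

\subsubsection{Theorem~\ref{thm:n}: Proof of upper bound}

We pass from the grid to the integers by writing numbers in base $M$. To control the carries we use an auxiliary coloring of the digits due to Pach and Tomon~\cite[Section~4]{PT}; the short verification is included.

\begin{prop}\label{prop:types}
The set $\{0,\dots,M-1\}$ can be partitioned into at most $k!\,(1+2k\log M)^2$ types so that the following holds. If $u$ and $u'$ have the same type, and $g,j$ are integers with $1\le g<k$ and $|j|<k$, then $u+j(u'-u)/g\in\{0,\dots,M-1\}$.
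\end{prop}

\begin{proof}
Put $\beta:=1+1/k$, and let the type of $u$ be
\[
\bigl(u\bmod k!,\ \lfloor\log_\beta(u+1)\rfloor,\ \lfloor\log_\beta(M-u)\rfloor\bigr).
\]
The number of types is as stated because $\log\beta\ge1/(2k)$. If $u$ and $u'$ have the same type, then $g$ divides $u'-u$, and $|u'-u|<\frac1k\min(u+1,M-u)$. So $u+j(u'-u)/g$ is an integer strictly between $-1$ and $M$.
\end{proof}

\begin{lem}\label{lem:upper}
Let $\gamma$ be the constant of Theorem~\ref{thm:grid}, and fix $0<\varepsilon<1$. Uniformly for $3\le k\le(\log n)^{1-\varepsilon}$,
\[
\log\ar([n],k)=O\bigl((\log n)^{1-\gamma\varepsilon/2}\log\log n\bigr).
\]
\end{lem}

\begin{proof}
Put $D:=\lceil(\log n)^{\varepsilon/2}\rceil$ and $M:=\lceil n^{1/D}\rceil$. It suffices to color $\{0,\dots,M^D-1\}$. The linear map $\pi(x):=\sum_{i=1}^Dx_iM^{i-1}$ is a bijection from the grid $\{0,\dots,M-1\}^D$ onto this set. Let the color of $\pi(x)$ consist of the types of the $D$ digits $x_i$, together with the color of $x$ in Theorem~\ref{thm:grid}.

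Let $m_0,\dots,m_{k-1}$ be a $k$-AP that is not rainbow. Say $m_i=\pi(x)$ and $m_{i+g}=\pi(x')$ have the same color, where $g\ge1$. By Proposition~\ref{prop:types}, the points
\[
x^{(j)}:=x+\frac{j-i}{g}(x'-x)\qquad(0\le j<k)
\]
belong to the grid, and by linearity $\pi(x^{(j)})=m_j$. These points are collinear, so they contain at most one monochromatic pair. Hence the $k$-AP is almost rainbow.

Since $\log M=O((\log n)/D)$, the logarithm of the number of colors is
\[
O\bigl(D(k\log k+\log\log n)\bigr)+O\bigl(D^{-\gamma}\log n\log\log n\bigr).
\]
The first term is $O((\log n)^{1-\varepsilon/2}\log\log n)$, and the second is $O((\log n)^{1-\gamma\varepsilon/2}\log\log n)$.
\end{proof}

Lemmas~\ref{lem:lower} and~\ref{lem:upper} prove Theorem~\ref{thm:n} with $c=\min(\kappa/2,\gamma/3)$.

%------------------------------------------------------------------
\subsection{Additional results}\label{ssec:more}

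In this section $c_0:=c/3$. Taking $\varepsilon=1/2$ in Theorem~\ref{thm:n}, we see that for fixed positive integers $A$ and $k\ge3$, and all large $n$,
\begin{equation}\label{eq:fixed}
\ar([An],k)\le\exp\bigl((\log n)^{1-c_0}\bigr).
\end{equation}
Our first consequence replaces progressions by arbitrary finite configurations.

\begin{cor}\label{cor:patterns}
Let $F$ be a finite subset of $\Z^m$. For all large $n$ there is a coloring of $[n]^m$ with at most $\exp((\log n)^{1-c_0})$ colors in which every set $x+dF\subseteq[n]^m$, with $d$ a nonzero integer, receives at least $|F|-1$ colors.
\end{cor}

\begin{proof}
We may assume that $0\in F$ and $|F|\ge2$. Choose a linear map $\lambda:\Z^m\to\Z$ that is injective on $F$, and a positive integer $j$ with $\lambda(F)\subseteq[-j,j]$. If $x+dF\subseteq[n]^m$, then $x\in[n]^m$ and $|d|<n$, and $\lambda$ maps $x+dF$ injectively into the $(2j+1)$-AP $\{\lambda(x)+id:|i|\le j\}$. All these progressions lie in one interval of length $O(n)$. Color that interval using~\eqref{eq:fixed}, and give each point of $[n]^m$ the color of its image under $\lambda$.
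\end{proof}

A symmetrically colored copy of a symmetric set $F\subset\Z$ of even size at least $4$ receives at most $|F|/2<|F|-1$ colors. So Corollary~\ref{cor:patterns} implies \cite[Conjecture~1.21]{DTZ}.

The motivation for that conjecture came from uniform sets. Following \cite[Definition~1.11]{DTZ}, let $\rho_k(\alpha)$ be the least limiting density of $k$-APs in sets $A_N\subseteq\Z_N$ with $\|1_{A_N}-\alpha\|_{U^{k-2}}\to0$ and $N\to\infty$. For odd $k\ge5$, Deng, Tidor and Zhao showed that $\rho_k(\alpha)$ is quasipolynomially small. For even $k$ they gave the following reduction, which combines their Proposition~2.4 and Lemmas~3.3, 4.2 and~4.3.

\begin{thm}[\cite{DTZ}]\label{thm:DTZ}
For each even $k\ge4$ there is a constant $C_k$ with the following property. Suppose that an $r$-coloring of $[n]$ has
\begin{enumerate}
\item[(a)] no monochromatic solution of $in_1+jn_2=(i+j)n_3$ in distinct integers $n_1,n_2,n_3$, where $i,j$ are positive integers with $i+j<k$, and
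\item[(b)] no $k$-AP whose $i$th and $(k+1-i)$th terms have the same color for every $i$.
\end{enumerate}
Then $\rho_k(\alpha)\le C_k/n$ whenever $0<\alpha\le1/(C_kr^{k-1})$.
\end{thm}

Our colorings therefore give a quasipolynomial bound for all even lengths as well.

\begin{cor}
For each even $k\ge4$ and all sufficiently small $\alpha>0$, we have $\rho_k(\alpha)\le\exp\bigl(-(\log(1/\alpha))^{1+c_0}\bigr)$.
\end{cor}

\begin{proof}
Let $n:=\lceil\exp(2(\log(1/\alpha))^{1+c_0})\rceil$ and $r:=\ar([kn],k)$, and restrict an optimal coloring of $[kn]$ to $[n]$. Each triple in (a) lies in a $k$-AP in $[kn]$, so both hypotheses of Theorem~\ref{thm:DTZ} hold. By~\eqref{eq:fixed}, $\log r=O((\log(1/\alpha))^{1-c_0^2})$, so $\alpha\le1/(C_kr^{k-1})$ when $\alpha$ is small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$\ar(\Z_n,k)$}\label{sec:Zn}

The lower bound in Theorem~\ref{thm:Zn} follows from Observation~\ref{obs:basic} and Lemma~\ref{lem:lower}. The upper bound follows from Lemma~\ref{lem:upper} and the next comparison.

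\begin{lem}\label{lem:Zn}
For $n\ge k\ge3$, we have $\ar(\Z_n,k)\le4k\cdot k!\cdot\ar([n],k)^2$.
\end{lem}

\begin{proof}
Put $L:=k!$, and write $\langle x\rangle$ for the representative of $x\in\Z_n$ in $\{0,\dots,n-1\}$. Let $\chi$ be a coloring of $\{0,\dots,n-1\}$ with $\ar([n],k)$ colors under which every $k$-AP is almost rainbow. Give $x\in\Z_n$ the color
\[
\Bigl(\lfloor4kL\langle x\rangle/n\rfloor,\ \chi(\langle Lx\rangle),\ \chi\bigl(\langle Lx+\lfloor n/2\rfloor\rangle\bigr)\Bigr).
\]
Let $x_j=x_0+jd$, $0\le j<k$, be a $k$-AP in $\Z_n$ that is not rainbow. Say $x_i$ and $x_{i+g}$ have the same color, where $g\ge1$. The integer $w:=\langle x_{i+g}\rangle-\langle x_i\rangle$ satisfies $gd\equiv w\pmod n$ and $0<|w|<n/(4kL)$. So $w':=(L/g)w$ satisfies $Ld\equiv w'\pmod n$ and $0<|w'|<n/(4k)$.

The integers $\langle Lx_0\rangle+jw'$ represent the elements $Lx_j$, and they form a $k$-AP of diameter less than $n/4$. After a shift by one of $\theta=0$ and $\theta=\lfloor n/2\rfloor$, they all lie in a single interval $[un,(u+1)n)$ with $u\in\Z$. For this $\theta$, the numbers $\langle Lx_j+\theta\rangle$ form a $k$-AP of integers in $\{0,\dots,n-1\}$. They receive at least $k-1$ colors under $\chi$, so $x_0,\dots,x_{k-1}$ is almost rainbow.
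\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conjectures and open questions}\label{sec:open}

The main problem left open is the exponent of $\log n$ in Theorem~\ref{thm:n}. Both of our bounds on it are independent of $k$ when $k$ is fixed, and we expect the same of the true exponent.

\begin{conj}
There is a constant $\theta\in(0,1)$ such that $\ar([n],k)=\exp\bigl((\log n)^{\theta+o(1)}\bigr)$ for every fixed $k\ge4$.
\end{conj}

Our lower bound uses only monochromatic triples. We do not know whether symmetric patterns force more colors than Behrend's construction uses.

\begin{quest}
Is $\ar([n],4)\le\exp\bigl((\log n)^{1/2+o(1)}\bigr)$?
\end{quest}

The restriction on $k$ in Theorem~\ref{thm:n} comes entirely from the congruence condition in Proposition~\ref{prop:types}.

\begin{quest}
How quickly can $k$ grow while $\ar([n],k)=n^{o(1)}$? Is $k=\lfloor(\log n)^2\rfloor$ possible?
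\end{quest}

Finally, Theorem~\ref{thm:grid} gives no information when $D$ is fixed and $M$ tends to infinity.

\begin{quest}
Can the factor $\log\log(3M)$ be removed from Theorem~\ref{thm:grid}?
\end{quest}

\end{document}
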